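\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Ulam's problem for the modular representations of the symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choose a composition factor $D^\lambda$ of the regular representation of $\sym_n$ with probability proportional to its multiplicity times its dimension. In characteristic zero this is the Plancherel measure, and the solution of Ulam's problem says that $\lambda$ has about $2\sqrt n$ rows. In characteristic $p$, neither the multiplicities nor the dimensions are known. We prove nevertheless that, for every fixed prime $p$, the number of rows divided by $\sqrt n$ converges in probability to $\frac{2p}{\pi}\sin\frac{\pi}{p}$. The same holds for Hecke algebras at roots of unity. The upper bound comes from James's regularization. For the lower bound, we approximate the regular character by restrictions of large projective Specht modules, in a norm that sees the unknown projective multiplicities. The approximation relies on a positivity theorem obtained from parity sheaves, on a determinantal estimate and on a quadrature argument.
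\end{abstract}
\maketitle

\section{Modular representations and associated ensembles of random partitions}

\subsection{Plancherel measure of a finite group over an arbitrary field}
Let $G$ be a finite group and $\Bbbk$ an algebraically closed field. A finite-dimensional $\Bbbk G$-module $V$ need not be semisimple, but its composition factors still define a probability measure on the simple modules:
$$\mathbb{P}_V[D]=\frac{[V:D]\,\dim D}{\dim V}.$$
For $V=\Bbbk G$, the multiplicity of $D$ is the dimension of its projective cover, and we call $\mathbb P_V$ the \textbf{modular Plancherel measure}. It is the stationary law of the tensor product Markov chains of \cite{BDLT20}. M\'eliot \cite{Mel10} presents asymptotic representation theory as the search for limit theorems for such measures along natural families of complex representations. We consider this question for the symmetric groups in positive characteristic.

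\subsection{Ensembles of random partitions in characteristics $0$ and $p$}
Three ensembles play a role in this paper.
\begin{enumerate}
\item \textbf{Plancherel measures}. Over $\C$, the simple $\sym_n$-modules are the Specht modules $S^\mu$, and $\mu$ has probability $(\dim S^\mu)^2/n!$. By \cite{LS77,VK77}, the rescaled boundary of $\mu$ converges uniformly in probability to the curve equal to $\Omega(u)=\frac2\pi(u\arcsin\frac u2+\sqrt{4-u^2})$ on $[-2,2]$ and to $|u|$ elsewhere. The number of rows $\ell(\mu)$ is equivalent to $2\sqrt n$, which solves Ulam's problem on monotone subsequences. Its fluctuations were found in \cite{BDJ99}. The Gelfand measures, proportional to $\dim S^\mu$, have the same limit shape \cite{Mel10}.

\item \textbf{Modular Plancherel measures}. In characteristic $p$, the simple modules $D^\lambda$ and their projective covers $P^\lambda$ are labelled by the $p$-regular partitions, in which no part occurs $p$ times. The measure is
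$$\M_n[\lambda]=\frac{\dim D^\lambda\,\dim P^\lambda}{n!}.$$
To sample it, pick $\mu$ under the Plancherel measure, and then pick a composition factor of $S^\mu$ according to $\mathbb P_{S^\mu}$. The decomposition numbers $[S^\mu:D^\lambda]$ are unknown, and James's conjecture on them is false \cite{Wil17}. The same formula defines a measure for the complex Hecke algebra of $\sym_n$ at a primitive $p$-th root of unity, for any integer $p\ge2$. Everything below applies to this case, with $\Bbbk=\C$.

\item \textbf{Regularized partitions}. The $N$-th ladder is the set of boxes $(i,j)$ with $i+(p-1)(j-1)=N$. Pushing the boxes of $\mu$ to the top of their ladders gives a $p$-regular partition $\mu^R$. James \cite{Jam76,Jam90} proved that $[S^\mu:D^{\mu^R}]=1$, and that $[S^\mu:D^\lambda]\neq0$ implies $\lambda\trianglerighteq\mu^R$. Rostam \cite{Ros23} found the limit shape, the first row and the first column of $\mu^R$ when $\mu$ has the Plancherel law.
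\end{enumerate}
Rostam's work is the closest to ours. It concerns a single composition factor of $S^\mu$, and this factor is negligible. Indeed, the partitions with at most $(2-\eps)\sqrt n$ rows have Plancherel probability at most $\E^{-cn}$ \cite{DZ99}. By the computation below, $\dim D^{\mu^R}\le\dim S^{\mu^R}$ is therefore exponentially smaller than $\dim S^\mu$ for a typical $\mu$.

\subsection{The number of rows of a random simple module}
The integer $\ell(\lambda)$ is the least $N$ such that $D^\lambda$ is a composition factor of $(\Bbbk^N)^{\otimes n}$.

\begin{theorem}[Law of large numbers for the number of rows]\label{main}
For every fixed $p$, under the measures $\M_n$,
$$\frac{\ell(\lambda)}{\sqrt n}\longrightarrow L_p=\frac{2p}{\pi}\sin\frac\pi p\qquad\text{in probability}.$$
\end{theorem}

Thus $L_2=4/\pi$, $L_3=3\sqrt3/\pi$, and $L_p\to2$ as $p\to\infty$. The constant is Rostam's constant for $\mu^R$, and the upper bound is essentially his.

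\begin{proof}[Proof of the upper bound]
We have $\ell(\lambda)\le\ell(\mu^R)$, and $\ell(\mu^R)<N$ as soon as the $N$-th ladder is not contained in $\mu$. With high probability, there is a box $(i,j)\notin\mu$ with $j-i=(u+o(1))\sqrt n$ and $i+j=(\Omega(u)+o(1))\sqrt n$, where $u=-2\cos\frac\pi p$. Its ladder has index $(\frac p2\Omega(u)+\frac{p-2}{2}u+o(1))\sqrt n=(L_p+o(1))\sqrt n$.
\end{proof}

The new result is the lower bound, Theorem \ref{lower}. Its proof goes as follows. The regular character is a limit of restrictions of projective Specht modules, and such a restriction is encoded by an atomic measure on a line. Each atom that we manage to remove forces $p$ more rows. Section \ref{secpos} proves a positivity theorem, which controls the effect of moving the atoms in terms of those that are ``occupied''. Section \ref{secatoms} shows that many atoms are unoccupied as long as their density exceeds an explicit threshold. Section \ref{secrows} removes atoms one at a time, down to this threshold.

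\section{Projective characters and effective polynomials}\label{secpos}

\subsection{A norm on projective characters}
We identify $S^\mu$ with the Schur function $s_\mu$, and $P^\lambda$ with its character $\sum_\mu[S^\mu:D^\lambda]\,s_\mu$. This is $s_\lambda$ plus terms that are lower for dominance. Let $\Gamma$ be the space of formal series $u=\sum_\lambda u_\lambda P^\lambda$. For $t>0$, set
$$v=\exp(t\,s_{(1)})\in\Gamma,\qquad \mass(u)=\E^{-t^2}\langle v,u\rangle,\qquad\|u\|=\sum_\lambda|u_\lambda|\,\mass(P^\lambda).$$

\begin{lemma}\label{criterion}
If $u\in\Gamma$ involves only Schur functions with at least $L$ rows, and if $t=\sqrt n$, then $\M_n[\ell(\lambda)<L]\le3\sqrt n\,\|v-u\|$.
\end{lemma}
\begin{proof}
By triangularity, $u_\lambda=0$ whenever $\ell(\lambda)<L$. For $|\lambda|=n$, we have $v_\lambda\,\mass(P^\lambda)=\E^{-n}\frac{n^n}{n!}\,\M_n[\lambda]$.
\end{proof}

We use the infinite wedge $s_\mu=x^{\mu'_1-1}\wedge x^{\mu'_2-2}\wedge\cdots$, where $\mu'$ is the conjugate partition; see \cite{Oko01}. For $j\in\Z/p\Z$, let $\Pi_j$ be the projection on the exponents congruent to $-1-j$. Let $E_j$ be the derivation induced by $x^{-1}\Pi_j$. It removes the boxes of one residue, so it comes from a summand of the restriction functor. The $E_j$ generate the nilpotent part $\mathfrak n$ of $\widehat{\mathfrak{sl}}_p$, and they preserve the span of the $P^\lambda$. For $h>0$ with $p\nmid h$, let $F_h$ be the derivation induced by $(-1)^{\lfloor h/p\rfloor}x^{-h}\Pi_0$. The $F_h$ are commuting root vectors of $\mathfrak n$.

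Put $r=p-1$. Let $M$ be a multiple of $p$, let $m=rM$, and let $\kappa$ be the $p$-core with columns $rM,r(M-1),\dots,r$. Then $s_\kappa=P^\kappa$. For $q\in1+x^{-1}\C[[x^{-1}]]$, define
$$\Psi_M(q)=(q\,x^{m-1})\wedge(q\,x^{m-1-p})\wedge\cdots\wedge(q\,x^{m-1-(M-1)p})\wedge x^{-M-1}\wedge x^{-M-2}\wedge\cdots,$$
so that $\Psi_M(1)=s_\kappa$. The first factor shows:
\begin{equation}\label{rows}
\text{if $q$ has degree at most $m-L$ in $x^{-1}$, all terms of $\Psi_M(q)$ have at least $L$ rows.}
\end{equation}
Multiplying $q$ by an element of $1+x^{-p}\C[[x^{-p}]]$ does not change $\Psi_M(q)$. Up to such a factor, one can write uniquely
$$q=1+\sum_{h>0,\ p\nmid h}(-1)^{\lfloor h/p\rfloor}\,w_h\,x^{-h}.$$
We call the $w_h$ the \textbf{coordinates} of $q$. Then $\Psi_M(q)=\exp(\sum_h w_hF_h)\,s_\kappa\in\Gamma$. Finally, let $X_j(a)\,q=q+ax^{-1}[q]_j$, where $[q]_j$ is the part of $q$ with exponents congruent to $-j$. We have $\exp(aE_j)\Psi_M(q)=\Psi_M(X_j(a)q)$.

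\subsection{Effective polynomials and their symmetries}
Let $\Phi$ be a polynomial in the coordinates. For a word $\bj=(j_1,\dots,j_k)$, let $\Phi(\bj)$ be the coefficient of $a_1\cdots a_k$ in $\Phi(X_{j_k}(a_k)\cdots X_{j_1}(a_1)1)$. We call $\Phi$ \textbf{effective} if $\bj\mapsto\Phi(\bj)$ is a nonnegative combination of the characters $\bj\mapsto\dim1_{\bj}N$ of simple graded modules over the Khovanov--Lauda--Rouquier (KLR) algebras of type $A^{(1)}_{p-1}$ over $\Bbbk$. We shall use three facts.
\begin{enumerate}[(E1)]
\item The polynomial $\Psi_M(q)_\lambda$ is effective. Its value on $\bj$ is the dimension of $\mathrm{Hom}(E_{j_k}\cdots E_{j_1}S^\kappa,D^\lambda)$, and the KLR algebra acts on the sum of these spaces, with nilpotent polynomial generators \cite{BK09,Rou08}.
\item If $\Phi$ is effective, then $\Phi(X_j(a)q)=\sum_ka^k\Phi_k(q)$ with effective $\Phi_k$. Indeed, $k!\,\Phi_k(\bj)=\Phi(\bj,j,\dots,j)$ is obtained by restricting modules.
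\item The linear part of an effective polynomial has nonnegative coefficients. Indeed, the coordinates of $X_{p-1}(a_{p-1})\cdots X_0(a_0)1$ are $w_h=a_0a_1\cdots a_{h-1}$, with indices modulo $p$. By (E2), $\Phi$ becomes a polynomial in the $a_j$ with nonnegative coefficients. The linear terms of $\Phi$ give distinct monomials, and only these have degree in $a_0$ one more than their degree in $a_{p-1}$.
\end{enumerate}
Let $h(d)=d+1+\lfloor d/r\rfloor$ be the increasing bijection from $\Z$ to $\Z\setminus p\Z$, and write $w[d]=w_{h(d)}$. The next result is an analogue, in any characteristic, of the invariance of dual canonical bases under twist maps \cite{KO18}. The use of open sets of quiver representations follows Kato \cite{Kat14} and McNamara \cite{McN17}.

\begin{proposition}[Reversal of the coordinates]\label{reversal}
If $\Phi(w[0],\dots,w[N-1])$ is effective, then so is $\Phi(w[N-1],\dots,w[0])$.
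\end{proposition}
\begin{proof}
Consider the quiver with arrows $j\to j-1$ for $1\le j\le p-1$, and one more arrow $p-1\to0$. Its complex preprojective representations correspond to the direct sums of line bundles $\mathcal O(d)$, $d\ge0$, on the weighted projective line $\mathbb P(1,r)$ \cite{GL87}. The representation attached to $\mathcal O(d)$ is $Y_d=\bigoplus_{j=0}^{p-1}\mathrm{Hom}(\mathcal O(j),\mathcal O(d))$. Its dimension vector is the weight of $F_{h(d)}$, and $\mathrm{Ext}^1(Y_d,Y_{d'})=0$ for $d\le d'$. Put $Y_{\bk}=\bigoplus_dY_d^{k_d}$. Let $\Fl_{\bj}(Y)$ be the variety of composition series of $Y$ of type $\bj$, read from the bottom.

\emph{Step 1.} If $\Phi=\sum_{\bk}\Phi_{\bk}\prod_dw[d]^{k_d}$, we claim that
\begin{equation}\label{hall}
\Phi(\bj)=\sum_{\bk}\Phi_{\bk}\;\chi(\Fl_{\bj}(Y_{\bk})),
\end{equation}
where $\chi$ is the Euler characteristic. The map $E_{j_k}\cdots E_{j_1}\mapsto\chi(\Fl_{\bj}(\cdot))$ embeds $U(\mathfrak n)$ in the convolution algebra of constructible functions, and root vectors become functions supported on indecomposables \cite{Lus91,Rie94}. A product $g$ of elements $X_j(a)$ factors as $\exp(\sum w_hF_h)\,g'$. Here the $w_h$ are the coordinates of $g1$, and $\log g'$ lies in the completed sum of the other root spaces. Subrepresentations of preprojectives are preprojective, so $g'$ does not contribute to $g(Y_{\bk})$. Ordering the $F_h$ so that all extensions split gives $g(Y_{\bk})=\prod_d(\epsilon_dw[d])^{k_d}$, for some constants $\epsilon_d$. The element $X_{p-1}(1)\cdots X_0(1)$ is the constant function $1$, and all its coordinates are $1$. Hence $\epsilon_d=1$, and \eqref{hall} follows.

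\emph{Step 2.} Fix a dimension vector, and let $G$ be the group acting on the space of representations. Let $\mathcal L_{\bj}$ be the direct image of the constant sheaf $\Bbbk$ from the space of representations with a composition series of type $\bj$. Put $\mathcal L=\bigoplus\mathcal L_{\bj}$, and let $Z$ be the space of representations with two composition series. By \cite[\S2]{Mak15}, for any quiver without loops, the KLR algebra is
$$\mathrm{Ext}^*_G(\mathcal L,\mathcal L)=H_*^G(Z;\Bbbk).$$
So the simple graded modules correspond to the indecomposable summands $\mathcal E$ of $\mathcal L$, up to shift, and their characters are the total multiplicities $\bj\mapsto[\mathcal L_{\bj}:\mathcal E]$. These characters are linearly independent \cite{KL09}.

Let $U$ be the set of the direct sums of $Y_0,\dots,Y_{N-1}$ with the given dimension vector. It is open and has finitely many orbits. Each stabilizer is an extension of a product of general linear groups by a unipotent group.

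For $Y\in U$, the variety $\Fl_{\bj}(Y)$ has an affine paving that is stable under a maximal torus of $\mathrm{Aut}\,Y$. For $Y=Y_d$, it is smooth because $Y_d$ is rigid, and a torus acts on it with isolated fixed points. For $Y=Y'\oplus Y''$ with $\mathrm{Ext}^1(Y'',Y')=0$, it is stratified by affine bundles over products of flag varieties of $Y'$ and $Y''$ \cite[\S3]{Zho22}. The assertion follows by induction.

Consequently, $\mathcal L|_U$ is a parity complex. Moreover, the torus-equivariant Borel--Moore homology of $\Fl_{\bj}(Y)\times\Fl_{\bj'}(Y)$ is even and spanned by algebraic cycles. These two properties pass to the $\mathrm{Aut}\,Y$-equivariant homology, which is a direct summand of it by the flag bundle formula. They then pass to $H_*^G(Z|_U;\Bbbk)$, by stratifying $U$ into orbits. Cycles extend by taking closures, so the restriction $\mathrm{End}(\mathcal L)\to\mathrm{End}(\mathcal L|_U)$ is onto. Each $\mathcal E|_U$ is therefore zero or indecomposable.

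An indecomposable parity complex on $U$ is determined up to shift by its support \cite{JMW14}, and every orbit closure occurs. To obtain the orbit of $Y_{\bk}$, concatenate, for decreasing $d$, the weakly increasing words whose weight is the dimension vector of $Y_d^{k_d}$. A generic representation with a series of this type is an iterated extension of the rigid modules $Y_d^{k_d}$, and this extension splits.

By \eqref{hall}, we conclude that $\Phi$ is effective if and only if
$$\sum_{\bk}\Phi_{\bk}\,\dim H^*(\mathcal F_{Y_{\bk}})\ge0$$
for every dimension vector and every indecomposable parity complex $\mathcal F$ on $[U/G]$.

\emph{Step 3.} The disjoint union of the $[U/G]$ is the stack of vector bundles on $\mathbb P(1,r)$ with summands among $\mathcal O(0),\dots,\mathcal O(N-1)$. The automorphism $\mathcal V\mapsto\mathcal V^\vee(N-1)$ permutes the indecomposable parity complexes and exchanges $Y_d$ with $Y_{N-1-d}$.
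\end{proof}

Two reversals compose to a translation. We may thus call a polynomial in $(w[d])_{d\in\Z}$ effective if its translates involving only indices $d\ge0$ are effective. This notion is invariant under the translations and reflections of $\Z$.

\subsection{A positivity theorem}
Let $T$ be the shift $(Tw)[d]=w[d-1]$. The next lemma is an elementary substitute for the geometric Eisenstein series; compare \cite{Kap97}.

\begin{lemma}[Extraction of an atom]\label{peel}
Let $\Phi$ be effective, and let $\gamma$ be a positive sequence with $\gamma[d+r]=z\gamma[d]$. Put $\nabla w=\gamma\cdot(1-T)(1-T^r)(w/\gamma)$. There are effective polynomials $\Phi_{J,k}$, finitely many of them nonzero for each $J$, such that
$$\Phi(c\gamma+w)=\lim_{J\to\infty}\sum_{k\in\Z}c^k\,\Phi_{J,k}(\nabla w).$$
The limit is uniform when $c$ stays in a compact subset of $\C^*$ and $|w[d]/\gamma[d]|\le C\varrho^{d_0-d}$ for $d\le d_0$. Here $\varrho<1$, and $d_0$ is the largest index occurring in $\Phi$.
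\end{lemma}
\begin{proof}
Translate the indices by $rJ$, and let $q$ have coordinates $(\nabla w)[d-rJ]$, $d\ge0$. Let $g=X_{p-1}(a_{p-1})\cdots X_0(a_0)$, where the $a_j$ are chosen so that $g1$ has coordinates $c\gamma[d-rJ]$. Each $a_j$ is a positive multiple of $c$, $1$ or $c^{-1}$. By (E2), the translate of $\Phi$, evaluated at $gq$, has the form $\sum_kc^k\Phi_{J,k}(\nabla w)$. It remains to compute the coordinates of $gq$.

After dividing all coordinates by $c\gamma[d-rJ]$, we may assume that all $a_j=1$. Let $\nu[d]$, $d\ge0$, be the rescaled coordinates of $q$. For $0\le j<r$, put
$$y=-x^{-p},\qquad\sigma_j(y)=\sum_{k\ge0}\big(\nu[rk]+\dots+\nu[rk+j]\big)\,y^k.$$
Applying the $X_j(1)$ in turn, we find that the coordinate of index $rk+j$ of $gq$ is the coefficient of $y^k$ in
$$\frac{1+\sigma_j}{1-y-y\sigma_{r-1}}=\frac1{1-y}+\left(\frac{\sigma_j}{1-y}+\frac{y\,\sigma_{r-1}}{(1-y)^2}\right)+\cdots.$$
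Only the values $k=J+O(1)$ matter. The first term gives $1$. The second gives $(1-T)^{-1}(1-T^r)^{-1}\nu$, which converges to $w/(c\gamma)$ at the corresponding index. The coefficient of $y^i$ in $\sigma_j$ is $O(\varrho^{r(J-i)})$. Hence the terms of degree $l\ge2$ in the $\sigma_j$ contribute at most $(CJ^2)^l\varrho^{r(l-1)J}$, and their sum tends to $0$.
\end{proof}

A \textbf{curve} is a nonzero sequence of holomorphic functions $\gamma[d](\zeta)$ on $\C^*$ such that $\gamma[d+r]=\zeta\gamma[d]$. It is \textbf{totally nonnegative} if all the minors of the matrix $([\zeta^k]\,\gamma[d])_{d,k\in\Z}$ are nonnegative.

\begin{theorem}[Positivity along a curve]\label{positivity}
Let $\Phi$ be effective, let $\gamma$ be a totally nonnegative curve, and let $z_1,\dots,z_k$ be distinct positive numbers. In any annulus centered at $0$ that contains no $z_i$, the function
$$\prod_{i=1}^k(\zeta-z_i)^{-2}\;\frac{\partial}{\partial\eps}\bigg|_{\eps=0}\Phi\Big(\sum_{i=1}^kc_i\,\gamma(z_i)+\eps\,\gamma(\zeta)\Big)$$
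has nonnegative coefficients as a polynomial in the $c_i$ and a Laurent series in $\zeta$.
\end{theorem}
\begin{proof}
For an interval $D$ of $l$ integers, put
$$W_D(\zeta_1,\dots,\zeta_l)=\frac{\det(\gamma[d](\zeta_a))_{d\in D,\,a\le l}}{\prod_{a<b}(\zeta_b-\zeta_a)}.$$
By the Cauchy--Binet formula, $W_D$ is a nonnegative combination of Schur Laurent polynomials. We may assume that no $W_D$ vanishes identically. Indeed, we can replace $\gamma$ by $\exp(\eta(T+T^{-1}))\gamma$ and let $\eta\downarrow0$, because this operator has a strictly totally positive matrix, and the matrix of $\gamma$ has nonzero minors of every order.

We argue by induction on $k$, for all the curves whose $W_D$ are nonzero with nonnegative Laurent coefficients. The case $k=0$ is (E3). This class of curves, the effectiveness of $\Phi$ and the conclusion are invariant under the reflection $\gamma[d](\zeta)\mapsto\gamma[-d](1/\zeta)$. So we may assume that $z_1$ is the smallest of the $z_i$, and that $z_1<|\zeta|$ on the annulus.

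Apply Lemma \ref{peel} to the sequence $\gamma(z_1)$, with $w=\sum_{i\ge2}c_i\gamma(z_i)+\eps\gamma(\zeta)$. The decay condition holds by the choice of $z_1$. A direct computation gives
$$\nabla\gamma(\zeta)=(\zeta-z_1)^2\,\widetilde\gamma(\zeta),\qquad\widetilde\gamma[d](\zeta)=\frac{W_{\{d-1,d\}}(z_1,\zeta)}{\zeta\,\gamma[d-1](z_1)}.$$
If $D$ starts at $d$, row elimination gives
$$\widetilde W_D(\zeta_1,\dots,\zeta_l)=\frac{W_{\{d-1\}\cup D}(z_1,\zeta_1,\dots,\zeta_l)}{\gamma[d-1](z_1)\,\zeta_1\cdots\zeta_l}.$$
So $\widetilde\gamma$ belongs to our class. We apply the induction hypothesis to $\widetilde\gamma$ and to each $\Phi_{J,k'}$, with the weights $c_i(z_i-z_1)^2$. Nonnegativity of the coefficients passes to the locally uniform limit $J\to\infty$.
\end{proof}

\section{Atoms of the regular character and occupation probabilities}\label{secatoms}

\subsection{The regular character as a limit of restrictions}
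For $f(x)=(1+tx/m)^m$ or $f(x)=\E^{tx}$, and for $h\in\Z$, define
$$u_h(\zeta)=\frac1p\sum_{x^p=-\zeta}x^hf(x),\qquad\gamma_h=(-1)^{\lfloor h/p\rfloor}(u_0u_{h-1}-u_{-1}u_h).$$
Then $u_{h+p}=-\zeta u_h$, and $\gamma[d]=\gamma_{h(d)}$ is a curve. Put $q_m=(1+\frac{m}{tx})^m$.

\begin{lemma}\label{curve}
Let $f=(1+tx/m)^m$. The polynomial $u_0$ has $m/p$ simple positive zeros $z_i$. The coordinates of $q_m$ are
$$w_h=\sum_i\frac{\gamma_h(z_i)}{-z_i\,u_{-1}(z_i)\,u_0'(z_i)},$$
and the denominators are positive. The curve $\gamma$ is totally nonnegative.
\end{lemma}
\begin{proof}
The Toeplitz matrix $A=([x^{l-h}]f)_{h,l\in\Z}$ is totally nonnegative. So is its principal submatrix on $p\Z$, whose symbol is $u_0(-\zeta)$. By \cite{ASW52}, all the zeros of $u_0$ are positive.

For $\zeta>0$, put $\Delta_{ij}=u_ju_i'-u_j'u_i$. Then $\Delta_{ii}=0$ and $\Delta_{i,i+p}=u_i^2$. Multiplying $f$ by $1+bx$ changes $\Delta_{ij}$ into $\Delta_{ij}+b(\Delta_{i+1,j}+\Delta_{i,j+1})+b^2\Delta_{i+1,j+1}$. Starting from $f=1$, we see that $\Delta_{ij}\ge0$ for $0\le j-i\le p$, and that $\Delta_{-1,0}>0$ after $p$ or more steps. At a zero of $u_0$, this says $-u_{-1}u_0'>0$. The formula for $w_h$ follows from $f(x)=\sum_{j=0}^{p-1}x^{-j}u_j(-x^p)$, by expanding each $u_j/u_0$ in partial fractions.

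Let $A'$ be the Schur complement in $A$ of the unitriangular principal submatrix on $p\Z$. We have
$$\sum_kA'_{h,pk+1}(-\zeta)^k=u_{h-1}-u_hu_{-1}/u_0.$$
A minor of $A'$ is a bordered minor of $A$, times the sign $(-1)^{\lfloor h/p\rfloor}$ for each row index $h$, and similarly for the columns. Hence the matrix of the coefficients of the $\gamma_h/u_0$, expanded at $0$, is totally nonnegative.

Its row of index $h-pJ$, with $h=p-1$ and $J\to\infty$, becomes proportional to $(z_1^{-k})_k$, where $z_1$ is the smallest zero. We may therefore add this row on top. Whitney's reduction theorem \cite{Whi52} says that total nonnegativity is preserved if we clear a positive first row by subtracting from each column a multiple of the previous one. This operation multiplies every $\gamma_h/u_0$ by $1-\zeta/z_1$. Repeating it for all the zeros, we obtain the matrix of $\gamma$.
\end{proof}

\begin{lemma}\label{limit}
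Let $\Psi^{(m)}$ be $\Psi_M(q_m)$ divided by its constant term. Suppose that $w^{(m)}_h\to w_h$ and $|w_h^{(m)}|\le C^h$. Then $\exp(\sum w_h^{(m)}F_h)\Psi^{(m)}$ converges coefficientwise to $\exp(\sum w_hF_h)\,v$ as $m\to\infty$.
\end{lemma}
\begin{proof}
The operator $1+ax^{-1}$ removes a horizontal strip. So the coefficient of $s_\mu$ in $\Psi^{(m)}$ is $(t/m)^{|\mu|}s_{\kappa/\mu}(1^m)/s_\kappa(1^m)$. Since $s_{\kappa/\mu}$ is the polynomial part of the $\mathrm{GL}_m$-module $V_\kappa\otimes V_\mu^*$, this coefficient is at most $(t/m)^{|\mu|}s_\mu(1^m)$. This bound converges to the coefficient of $s_\mu$ in $v$.

Tensor $V_\kappa$ with $(\C^m)^*$ a fixed number $k$ of times, and at each step choose a summand with probability proportional to its dimension. By Weyl's formula, each step lowers the last coordinate of the weight with probability at most
$$\frac{C_k}{m}\prod_{i<m}\Big(1+\frac{r}{pi}\Big)=O(m^{-1/p}).$$
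So the polynomial part of $V_\kappa\otimes(\C^{m})^{*\otimes k}$ has relative dimension tending to $1$. The bounds above are therefore asymptotically attained, and $\Psi^{(m)}\to v$.

By Littlewood's identity for $\sum_\mu s_\mu$, the coefficients of degree $k$ of $\Psi^{(m)}$ add up to $O(R^{-k})$ for every $R$, uniformly for large $m$. A partition of size at most $k$ has at most $k$ rim hooks of each length, so the matrix entries of $\exp(\sum w_h^{(m)}F_h)$ starting from degree $k$ are $O(C_1^k)$. We conclude by dominated convergence.
\end{proof}

From now on $f=\E^{tx}$ and $t$ is large. By Hurwitz's theorem, $u_0$ has only positive zeros. Since its order is $1/p$, it is the product of the factors $1-\zeta/z$. Fix a set $I\subset\R\setminus\{0\}$ made of two compact intervals. The constants $c,C>0$ do not depend on $t$. We write
$$\zeta=y^p,\quad y=\E^\theta,\quad\alpha=\cos\tfrac\pi p,\quad\beta=\sin\tfrac\pi p,\quad\delta=t^{-1/2},\quad\mathcal R=I+\I[-2\delta,2\delta].$$
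For $\theta$ in a fixed complex neighborhood of $I$, the roots $x_\pm=y\,\E^{\pm\I\pi/p}$ dominate, and
$$u_h=\tfrac2p\,y^h\,\E^{t\alpha y}\big(\cos(t\beta y+\tfrac{h\pi}p)+O(\E^{-ct})\big).$$
Hence the zeros of $u_0$ over $I$ are the solutions of $\Theta_0(\theta)\in\Z$, for a real analytic function $\Theta_0=t\beta y/\pi+\frac12+O(\E^{-ct})$. Define
\begin{gather*}
\omega(\theta)=\frac{p\,y\,\Theta_0'(\theta)}{u_0\,\partial_\theta(yu_{-1})-yu_{-1}\,\partial_\theta u_0}=\frac{p^3y}{4\pi\beta}\,\E^{-2t\alpha y}\,(1+O(\E^{-ct})),\\
F(\theta)=\omega(\theta)\sum_{h>0}\gamma_h(\zeta)F_h.
\end{gather*}
For a function $\Theta$ with $\Theta'>0$ on $I$, we introduce the atomic measure
$$\nu_\Theta=\sum_{\theta\in I,\ \Theta(\theta)\in\Z}\frac{\delta_\theta}{\Theta'(\theta)}.$$
The factor $\omega$ is chosen so that the zeros over $I$ contribute exactly $\int F\,d\nu_{\Theta_0}$ to $\sum w_hF_h$, in the limit of Lemma \ref{curve}.

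For any positive measure $\nu=\sum_ic_i\delta_{\theta_i}$ on $I$ with finitely many atoms, put
$$\Psi[\nu]=\exp\Big(\int F\,d(\nu-\nu_{\Theta_0})\Big)v\in\Gamma.$$
For a set $O$ of atoms, called the \textbf{occupied} atoms, put
$$\Psi_O=\prod_{i\in O}\big(1-\E^{-c_iF(\theta_i)}\big)\prod_{i\notin O}\E^{-c_iF(\theta_i)}\;\Psi[\nu].$$
Thus $\Psi_O$ is the part of $\Psi[\nu]$ in which exactly the variables $c_i$, $i\in O$, occur, and $\sum_O\Psi_O=\Psi[\nu]$. Let $Q_O(\zeta)=\prod(1-\zeta/z)$, where $z$ runs over the $\E^{p\theta_i}$ with $i\in O$ and over the zeros of $u_0$ outside $\E^{pI}$.

\begin{proposition}\label{states}
\leavevmode
\begin{enumerate}[(a)]
\item If $\nu$ has $R$ fewer atoms than $\nu_{\Theta_0}$, then $\Psi[\nu]$ involves only Schur functions with at least $pR$ rows.
\item For every $\lambda$, the entire function $(F(\theta)\Psi_O)_\lambda/\omega(\theta)$ of $\zeta$, divided by $Q_O(\zeta)^2$, has nonnegative Laurent coefficients in each annulus centered at $0$ and free of zeros of $Q_O$.
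\end{enumerate}
\end{proposition}
\begin{proof}
Take $m$ finite. In the formula of Lemma \ref{curve}, delete the atoms that converge to those of $\nu_{\Theta_0}$, and add the terms $c_i\,\omega(\theta_i)\,\gamma(\E^{p\theta_i})$, where $\gamma$ is the curve at level $m$. The resulting coordinates are those of a rational function with denominator $\prod(1+zx^{-p})$, the product being over the atoms. In case (a) there are $m/p-R$ atoms. After clearing the denominator, $q$ has degree at most $m-pR$, and \eqref{rows} applies. For (b), apply (E1) and Theorem \ref{positivity} to the atoms of $O$ and to those outside $\E^{pI}$. Both conclusions pass to the limit by Lemma \ref{limit}.
\end{proof}

\subsection{Probability that given atoms are all occupied}
The critical density of atoms is
$$\rho_*(\theta)=\frac{t\beta}\pi\,\max(\E^\theta-\E^{-\theta},0).$$
On $\mathcal R$, we set $g(\theta)=\exp(\pi\rho_*(\re\theta)\,|\im\theta|)$.

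\begin{proposition}[Existence of unoccupied atoms]\label{holes}
Fix $\eta>0$. There are $C$ and $\varrho<1$ such that the following holds for large $t$. Let $W\subset I$ consist of at most $\log^2t$ points $\theta_i$, at mutual distances at least $t^{-2/3}$. Let $0<c_i\le1/(\rho_*(\theta_i)+\eta t)$. Let $\xi$ be a complex measure on $\mathcal R$ with $\int g^2\,d|\xi|\le t^{-3}$. Then
$$\Big|\,\mass\Big(\prod_{i\in W}\big(1-\E^{-c_iF(\theta_i)}\big)\;\E^{\int F\,d\xi}\;v\Big)\Big|\le C\varrho^{|W|}.$$
\end{proposition}
\begin{proof}
\emph{Step 1: a Fredholm determinant.} Put $G(x)=\E^{t(x-1/x)}$, and let $\Pi_-$ be the projection on negative exponents. As in \cite{Oko01}, $\E^{-t^2/2}v$ is the wedge of the range of the projection $K=G\Pi_-G^{-1}$. The operator $\exp(\sum w_hF_h)$ is induced by $1+\sigma\Pi_0$, where $\sigma=\sum(-1)^{\lfloor h/p\rfloor}w_hx^{-h}$. By Wick's theorem, the expectation of the operator induced by $1+A$ is $\det(1+KA)$ for $A$ of finite rank. We truncate $\sigma\Pi_0$, and use that $\Pi_0\Pi_-\sigma\Pi_0=0$ and that $K-\Pi_-$ is trace class. This gives
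$$\mass\big(\exp(\textstyle\sum w_hF_h)\,v\big)=\det\big(1+\Pi_0(K-\Pi_-)\sigma\big)$$
for polynomial $\sigma$. After conjugation by $x$, the kernel with respect to $dx'/(2\pi\I x')$ is $L(x,x')\sigma(x')$, where
$$L(x,x')=\frac1p\sum_{\tilde x^p=x^p}\frac{\tilde x}{\tilde x-x'}\left(\frac{G(\tilde x)}{G(x')}-1\right).$$
This function is holomorphic on $(\C^*)^2$. By continuity, the formula holds whenever $|w_h|\le C^h$, on a large enough circle.

For the operator $F(\theta)$, the function $\sigma$ is
$$\sigma_\theta(x)=\sum_{a^p=-\zeta}\frac{b_a\,a}{x-a},\qquad b_a=\frac{\omega}{p}\,\E^{ta}\Big(\frac{u_0}{a}-u_{-1}\Big).$$
We have $\sum_ab_a=0$ and $b_{x_\pm}=\pm\frac p{2\pi\I}+O(\E^{-ct})$. For the other roots, $|b_a|\le\exp(t\re(a-\alpha y)+C\sqrt t)$ on $\mathcal R$.

We shrink the contour to the unit circle, where $\sigma_\theta$ is bounded. This produces point masses $b_a$ at the roots $a$ when $\re\theta>0$. Since $L(x,x')$ depends on $x$ only through $x^p$, we can merge the points with the same $p$-th power. We obtain an operator on the disjoint union of a circle and of a set of points $\theta$ with $\re\theta>0$. The column of a point $\theta$ is $\sum_ab_aL(\cdot,a)$, and the column of a point of the circle is the average of $\sigma(x')L(\cdot,x')$ over the $p$ values of $x'$.

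\emph{Step 2: size of the kernel.} In both kinds of columns, the coefficients add up to zero. The term $-1$ in $L$ contributes $-x^p/(x^p-x'^p)$, so it cancels. Put $J(\theta)=g(\theta)\,\E^{2t\alpha\sinh\re\theta}$. For $\theta\in\mathcal R$ with $\re\theta>0$, and for every root $a$,
$$|G(a)|\le CJ(\theta),\qquad|b_a/G(a)|\le Cg(\theta)^2/J(\theta).$$
This follows from $|G(a)|=\exp(2t\sinh(\re\theta)\cos\arg a)$ and from the estimates on $b_a$.

Divide the row of $\theta$ by $J(\theta)$, and multiply its column by $J(\theta)$. The entry between $\zeta$ and $\zeta'$ is then at most
\begin{equation}\label{kernel}
C\min\big(t,|\zeta-\zeta'|^{-1}\big)
\end{equation}
times the weight of the column. This weight is $\sup|\sigma|$ times arc length on the circle, and $g^2$ times the absolute value of the mass for a point. The bound $Ct$ comes from the maximum principle in $x$, on a disc of radius of order $1/t$.

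The terms $\tilde x=x'$ give $L(x,x)=\frac tp(x+1/x)+\cdots$. For real $\theta>0$, the diagonal entry of the point $\theta$ is thus
$$A(\theta)=\sum_ab_aL(a,a)=\rho_*(\theta)+O(1).$$
We set $A(\theta)=0$ for $\theta<0$. For both signs of $\theta$, the trace on the circle is
$$B(\theta)=\oint\sigma_\theta(x)L(x,x)\,\frac{dx}{2\pi\I x}=\frac{t\beta}{\pi}\,\E^{-|\theta|}+O(1).$$

\emph{Step 3: inclusion and exclusion.} For $\eps\in\{0,1\}^W$, apply the above to the measure $\xi-\sum\eps_ic_i\delta_{\theta_i}$. The diagonal factors $1-\eps_ic_iA(\theta_i)$ are bounded away from $0$. Pull them out of the corresponding columns. What remains is $\det(1+\mathcal B(\eps))$, where $\mathcal B(\eps)$ has zero diagonal entries on $W$. It is an affine function of $\eps$, because $\eps_i/(1-\eps_ic_iA)=\eps_i/(1-c_iA)$ for $\eps_i\in\{0,1\}$. Its trace is $-\sum\eps_ic_iB(\theta_i)$, plus a term $O(t^{-2})$ that does not depend on $\eps$.

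Take as reference measure the arc length on the circle, the counting measure on $W$, and $t\,g^2|\xi|$. By \eqref{kernel} and the separation of $W$, the Hilbert--Schmidt norm of $\mathcal B(\eps)$ is at most $Ct^{-1/3}\log^4t\cdot\max(1,\max_i|\eps_i|)$ for complex $\eps$. Recall Carleman's bound $|\E^{-\mathrm{tr}\,\mathcal B}\det(1+\mathcal B)|\le\exp(\|\mathcal B\|_2^2/2)$. It shows that the original determinant equals
$$\prod_i\pi_i^{\eps_i}\cdot D(\eps),\qquad\pi_i=(1-c_iA(\theta_i))\,\E^{-c_iB(\theta_i)},$$
where $D$ is entire and bounded on the polydisc $|\eps_i|\le t^{1/4}$.

We now sum over $\eps$ with the signs $(-1)^{\sum\eps_i}$. Expanding $D$ in Taylor series and using Cauchy's estimates, we get the bound
$$C\prod_{i\in W}\Big(|1-\pi_i|+|\pi_i|\sum_{k\ge1}t^{-k/4}\Big).$$
By the assumption on $c_i$, each $\pi_i$ lies within $O(1/t)$ of an interval $[c,1]$. The result follows.
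\end{proof}

\section{Asymptotics of the number of rows under the modular Plancherel measures}\label{secrows}

\subsection{Removing atoms by a quadrature argument}
The initial density of atoms exceeds the critical one by
$$\Theta_0'(\theta)-\rho_*(\theta)=\frac{t\beta}\pi\,\E^{-|\theta|}+o(1).$$
The total surplus on the real line is $2t\beta/\pi=L_pt/p$, which explains the constant.

Fix $\eps>0$, and put $R=\lfloor(1-\eps)t\beta/\pi\rfloor$. Choose compact intervals $I_\pm\subset\pm(0,\infty)$, with union $I$, and smooth nondecreasing functions $\chi_\pm$ going from $0$ to $1$, with $\chi_\pm'$ supported in the interior of $I_\pm$. We can choose them independently of $t$, and in such a way that, for some $\eta>0$,
$$\Theta_0'-R\chi_+'-R\chi_-'\ge\rho_*+2\eta t\qquad\text{on }I.$$
We subtract each $\chi_\pm$ from $\Theta_0$, one at a time, $R$ times in all. Each of these $2R$ steps removes one atom.

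Consider a step from $\Theta+\chi$ to $\Theta$, and put $\rho=\Theta'$. All the derivatives of $\Theta$ are $O(t)$. Fix a smooth cutoff $\psi$, supported in the interior of the relevant interval and equal to $1$ near a smaller interval. In the latter, pick a point $\theta_*$ with $\Theta(\theta_*)\notin\Z$. For $0<\tau\le1$, set
\begin{gather*}
H_\tau(\theta)=\frac12+\frac1\pi\arctan\frac{\theta-\theta_*}\tau,\qquad H_0=1_{(\theta_*,\infty)},\\
\vartheta_\tau=\Theta+(\psi-1)(H_\tau-H_0)+\tau\big(\chi-H_0-\psi\,(H_1-H_0)\big),\qquad\Theta_\tau=\vartheta_\tau+H_\tau .
\end{gather*}
The function $\vartheta_\tau-\Theta$ is smooth in $(\theta,\tau)$, with bounded derivatives. At $\tau=1$, we have $\Theta_\tau=\Theta+\chi$. Moreover, $\Theta_\tau$ does not depend on $\tau$ near the endpoints of $I$, and $\Theta_\tau'\ge\rho_*+\eta t$. Write $\nu_\tau=\nu_{\Theta_\tau}$ for $\tau>0$. As $\tau\to0$, one atom tends to $\theta_*$ while its weight tends to $0$, and $\nu_\tau\to\nu_\Theta$.

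The next lemma is a version of the classical error estimate for the trapezoidal rule.

\begin{lemma}[Quadrature]\label{quadrature}
For every $A$, there are complex measures $\xi_\tau=\xi'_\tau+\xi''_\tau$ on $I+\I[-\delta,\delta]$, supported away from the endpoints of $I$, such that
$$\partial_\tau\int f\,d\nu_\tau=\int f\,d\xi_\tau$$
for every $f$ holomorphic on $\mathcal R$. The measure $\xi'_\tau$ is carried by the lines $|\im\theta|=\delta$. With $e(\theta)=\exp(2\pi\rho(\re\theta)|\im\theta|)$, we have
$$\int e\,d|\xi_\tau'|\le Ct^2,\qquad\int e\,d|\xi_\tau''|\le C_At^{-A}.$$
\end{lemma}
\begin{proof}
Put
$$b=\E^{2\pi\I\Theta_\tau}=\frac{\theta-\theta_*-\I\tau}{\theta-\theta_*+\I\tau}\;\E^{2\pi\I\vartheta_\tau}.$$
Then $\nu_\tau$ is the weak limit of $(1+2\re\frac{ab}{1-ab})\,d\theta$ as $a\uparrow1$. Let $\psi_1$ be a smooth cutoff, supported in the interior of $I$ and equal to $1$ wherever $\Theta_\tau$ depends on $\tau$. Extend $\psi_1$ and $\vartheta_\tau$ to the strip $0\le\varphi=\im\theta\le\delta$ by their Taylor polynomials of order $N\geq 4$ in $\I\varphi$. Their $\bar\partial$-derivatives are $O(t\varphi^N)$, and $\im\vartheta_\tau=(\rho+O(1))\varphi$. Hence
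$$|b|\le C/e(\theta),\qquad1-|b|\ge c\varphi,\qquad|\partial_\tau b|\le C/(\varphi\,e(\theta)).$$
The function $\Xi=\psi_1\,a\,\partial_\tau b/(1-ab)^2$ therefore satisfies, uniformly in $a$,
$$e\,|\Xi|\le C\varphi^{-3},\qquad e\,|\bar\partial\Xi|\le C_Nt\varphi^{N-4}.$$
By Stokes' formula, $\int_\R f\,\Xi$ is the integral of $f\,\Xi$ on the line $\varphi=\delta$, plus $2\I$ times the area integral of $f\,\bar\partial\Xi$. We treat $\overline\Xi$ in the same way in the lower half-plane. It remains to integrate in $\tau$, to let $a\uparrow1$, and to take $N$ large.
\end{proof}

Let $\xi$ be the sum of the integrals of the $-\xi_\tau$ over the steps performed so far. Since $\rho\ge\rho_*+2\eta t$ at every step, we have at all times
\begin{equation}\label{small}
\Psi[\nu_\tau]=\E^{\int F\,d\xi}\,v,\qquad\int g^2\,d|\xi|\le t^{-4},
\end{equation}
provided that $A$ is large enough.

\subsection{Stability of the projective multiplicities and end of the proof}
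Divide $I$ into intervals of length between $t^{-3/5}$ and $2t^{-3/5}$. A set $O$ of atoms of $\nu_\tau$ is \textbf{good} if each of these intervals contains an atom that is not in $O$. By Proposition \ref{states}(b), $F(\theta)\Psi_O$ has nonnegative coordinates for real $\theta$. Put
$$\mass_O=\int_I\mass\big(F(\theta)\Psi_O\big)\,d\theta\ge0.$$

\begin{lemma}[Growth off the real line]\label{growth}
On the support of $\xi_\tau$, we have
$$\|F(\theta)\Psi_O\|\le t^C\,e(\theta)\,\mass_O.$$
If $O$ is good and $|\im\theta|=\delta$, the right-hand side can be multiplied by $\exp(-ct^{1/10})$.
\end{lemma}
\begin{proof}
Fix $\lambda$, and put $f(\theta)=(F(\theta)\Psi_O)_\lambda$ and $\theta=\theta'+\I\varphi$. We have $|\omega(\theta)|\le C\omega(\theta')$, since $t\varphi^2$ is bounded. A Laurent series with nonnegative coefficients is largest on the positive axis. So Proposition \ref{states}(b) gives, if $\theta'$ is not an atom,
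$$|f(\theta)|\le Cf(\theta')\prod_{Q_O(z)=0}\frac{|\zeta-z|^2}{(|\zeta|-z)^2}.$$

The factor of a zero $z$ outside $\E^{pI}$ is at most $1+C\varphi^2/(1+z)$. Moreover, $\sum_z1/(1+z)=-u_0'(-1)/u_0(-1)=O(t)$, the sum being over all the zeros of $u_0$. So the product of these factors is bounded.

The factor of an atom $\theta_i\in I$ is
$$1+\frac{\sin^2(p\varphi/2)}{\sinh^2(p(\theta'-\theta_i)/2)}\le1+\frac{\varphi^2}{(\theta'-\theta_i)^2}.$$
The number $\mathcal N(u)$ of atoms within distance $u$ of $\theta'$ is at most $2\rho(\theta')u+C(1+tu^2)$, and also at most $Ct$. Let $u_*$ be the distance from $\theta'$ to the nearest atom. Summing over all the atoms, occupied or not, we get
\begin{align*}
\sum_i\log\Big(1+\frac{\varphi^2}{(\theta'-\theta_i)^2}\Big)&=\int_{u_*}^\infty\frac{2\varphi^2\,\mathcal N(u)}{u(u^2+\varphi^2)}\,du\\
&\le2\pi\rho(\theta')|\varphi|+C\log t+C\log(1+1/u_*).
\end{align*}
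If $O$ is good and $|\varphi|\ge\delta-1/t$, at least $ct^{1/10}$ atoms within distance $\delta/2$ of $\theta'$ are unoccupied. Each of them contributes at least $1$ to this sum, and does not occur in the product.

Finally, $\log|f|$ is subharmonic. We average our bound on it over a disc of radius $1/t$. The average of $\log(1+1/u_*)$ is $O(\log t)$, and $\rho|\varphi|$ varies by $O(1)$. By Jensen's inequality, the average of $\log f(\theta')$ is at most $\log(Ct\int_If)$. Thus $|f(\theta)|\le t^Ce(\theta)\int_If$, with the announced gain in the good case. We multiply by $\mass(P^\lambda)$ and sum over $\lambda$.
\end{proof}

\begin{theorem}[Lower bound on the number of rows]\label{lower}
For all $\eps>0$ and $A>0$,
$$\M_n\big[\ell(\lambda)\le(1-\eps)L_p\sqrt n\big]=O(n^{-A}).$$
\end{theorem}
\begin{proof}
For a set $W$ of atoms of $\nu_\tau$, we have
$$\sum_{O\supset W}\Psi_O=\prod_{i\in W}\big(1-\E^{-c_iF(\theta_i)}\big)\,\Psi[\nu_\tau],\qquad c_i=\frac1{\Theta_\tau'(\theta_i)}\le\frac1{\rho_*(\theta_i)+\eta t}.$$
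Suppose that $W$ is as in Proposition \ref{holes}. By \eqref{small}, we can apply that proposition to the measures $\xi+a\delta_\theta$, with $\theta\in I$ and $|a|\le t^{-4}$. Cauchy's estimate for the derivative at $a=0$ gives
$$\sum_{O\supset W}\mass_O\le Ct^4\varrho^{|W|}.$$

Taking $W=\emptyset$, we get $\sum_O\mass_O\le Ct^4$. Consecutive atoms are at distance $O(1/t)$. So in each interval of our subdivision we can fix a set $W$ of $\lfloor\log^2t\rfloor$ atoms at mutual distances at least $t^{-2/3}$. A set $O$ that is not good contains one of these $W$. Therefore
$$\sum_{O\text{ not good}}\mass_O\le Ct^5\varrho^{\log^2t}.$$

By Lemma \ref{quadrature}, $\partial_\tau\Psi[\nu_\tau]=\sum_O\int F(\theta)\Psi_O\,d\xi_\tau(\theta)$. Lemma \ref{growth} now gives
$$\|\partial_\tau\Psi[\nu_\tau]\|\le t^C\Big(\exp(-ct^{1/10})+\varrho^{\log^2t}+C_At^{-A}\Big),$$
where the exponent $C$ does not depend on $A$.

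We integrate in $\tau$ and sum over the $2R$ steps, starting from $\Psi[\nu_{\Theta_0}]=v$. The final vector $u$ satisfies $\|v-u\|=O(t^{-A})$ for every $A$. By Proposition \ref{states}(a), it involves only Schur functions with at least $2pR\ge(1-\eps)L_pt-2p$ rows. Since $\eps$ is arbitrary, Lemma \ref{criterion} with $t=\sqrt n$ ends the proof.
\end{proof}

Together with the upper bound of the first section, this proves Theorem \ref{main}.

We close with the questions that our argument leaves open. It determines the first column of $\lambda$, but we do not prove that $\lambda$ has a limit shape. We do not find the order of the fluctuations of $\ell(\lambda)$ either. Finally, one can reduce the Gelfand model of \cite{Mel10} modulo $p$ and pick a composition factor. The upper bound $L_p\sqrt n$ holds for this ensemble, since it only uses the limit shape of $\mu$. We expect that it is sharp, and that a proof would need a Pfaffian version of Proposition \ref{holes}.

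\end{document}
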